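\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\bv}{\mathbf v}
\newcommand{\hmu}{\widehat\mu}
\newcommand{\bphi}{\boldsymbol\varphi}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Frob}{Frob}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
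\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem{mydef}[equation]{Definition}

\title{The Loughran--Santens conjecture for nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Extensions of a number field with Galois group~$G$ are rational points of the stack~$BG$. By analogy with Peyre's constant, Loughran and Santens have predicted the leading constant in the asymptotic formula for their number, as well as their limiting distribution. We prove both predictions for every finite nilpotent group over every number field, when the extensions are ordered by the product of the ramified primes. The proof applies to a larger class of heights, which includes the discriminant for unitriangular groups over finite fields. For arbitrary heights, we obtain an upper bound with the predicted power of the logarithm, up to~$\varepsilon$.
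\end{abstract}

\maketitle

\section{Introduction}

\subsection{Malle conjecture}
A basic problem of arithmetic statistics is to count the extensions of a number field with a given Galois group. For Galois extensions, the expected answer has the following form~\cite{Malle}.

\begin{conj}
Let~$k$ be a number field and let~$G$ be a non-trivial finite group. There exist $a,b,c>0$ such that the number of Galois extensions of~$k$ with group~$G$ and with discriminant of norm at most~$X$ is asymptotic to $cX^{1/a}(\log X)^{b-1}$.
\end{conj}

Wright~\cite{Wright} proved this for abelian groups. For nilpotent groups, Kl\"uners and Malle~\cite{KM} determined the exponent of~$X$, and Kl\"uners~\cite{Kluners} gave upper bounds in which the power of the logarithm is in general larger than predicted. Asymptotic formulas are known when the elements of minimal order are central~\cite{KP1}, for~$D_4$ \cite{SV}, and for further groups in which these elements lie in one or a few abelian normal subgroups \cite{ALOWW,AB}.

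Since the work of Wood~\cite{Wood} on abelian groups, the product of the ramified primes has been regarded as a better behaved ordering than the discriminant. Every kind of tame ramification then affects the power of the logarithm, and few non-abelian cases are understood. There are results for~$S_3$ \cite{ST} and for~$D_4$ \cite{HZ}. Alberts and Bucur~\cite{AB} treat groups of nilpotency class two under a hypothesis of Lindel\"of type, without determining~$b$ or~$c$. Koymans and Pagano~\cite{KP2} showed that already in class two, extensions containing a cyclotomic subfield can produce an unexpected power of the logarithm. Corrected exponents are proposed in \cite{KP2,Wang}.

\subsection{The leading constant}\label{setting}
The problem is now seen as a case of the Manin conjecture for stacks.
\begin{itemize}
\item Ellenberg, Satriano and Zureick-Brown~\cite{ESZB} and Darda and Yasuda \cite{DY1,DY2} define heights on stacks. The conjectures of the latter authors predict both~$a$ and~$b$ for~$BG$, once a thin set is removed.
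\item Loughran and Santens \cite{LS,LS2} predict the constant~$c$ and the distribution of the local behaviour of the extensions. Their formula involves a Brauer group of~$BG$, including its transcendental part. The abelian case is treated in~\cite{Tavernier}, and the case of function fields with a large field of constants in~\cite{Santens}.
\item Miller and Santens~\cite{MS} compute the prediction for the Heisenberg group over~$\FF_4$, ordered by the discriminant. They find a sum of two different Euler products, and state it as a conjecture.
\end{itemize}

We recall the prediction, in a form which allows one to fix a subextension. Put $\Gamma=\Gal(\overline k/k)$. For a place~$v$, let $\Gamma_v\subset\Gamma$ be a decomposition group. If~$v$ is finite, let~$I_v$ be the inertia group and let~$q_v$ be the norm of~$v$. Set
$$n=\#G,\qquad \mu=\bigcup_r\mu_{n^r},\qquad \hmu=\varprojlim_r\mu_{n^r}.$$
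Let $N\neq1$ be a normal subgroup of~$G$ and let $\pi:\Gamma\to G/N$ be a surjective homomorphism. (All homomorphisms and cochains are continuous.) The case of all $G$-extensions is $N=G$. Let~$E_0$ be the image of~$\Gamma$ in $G/N\times\Gal(k(\mu)/k)$, and let~$E$ be the preimage of~$E_0$ in $G\times\Gal(k(\mu)/k)$.

A {\it lift} is a homomorphism $\varphi:\Gamma\to G$ which reduces to~$\pi$. We also regard it as a homomorphism $\Gamma\to E$, and call it {\it generic} if the latter is surjective. We call it {\it regular} if~$\Gamma$ and~$E$ have the same image in $G\times\Gal(k(\mu_{\exp(G)})/k)$. Thus, for $N=G$, the regular lifts correspond to the $G$-extensions which are linearly disjoint from $k(\mu_{\exp(G)})$.

Let~$\Lambda_v$ be the finite set of {\it local lifts} $\varphi_v:\Gamma_v\to G$ of~$\pi$. We assume that no~$\Lambda_v$ is empty, since otherwise there is nothing to count. Let~$S$ be any finite set of places containing the infinite places, those dividing~$n$ and those ramified in~$\pi$. The group~$E$ acts on $N(-1):=\Hom(\hmu,N)$, through its actions on~$\hmu$ and on~$N$. For $v\notin S$, the restriction of $\varphi_v\in\Lambda_v$ to~$I_v$ factors through the tame character $I_v\to\hmu$. The resulting element of~$N(-1)$ is the {\it type} of~$\varphi_v$.

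A {\it height} $H=\prod_vH_v$ is given by functions $H_v:\Lambda_v\to\RR_{>0}$, invariant under conjugation by~$N$, such that $H_v(\varphi_v)=q_v^{w(x)}$ when $v\notin S$ and~$\varphi_v$ has type~$x$. Here $w:N(-1)\to\RR$ is an $E$-invariant function with $w(1)=0$ and $w(x)\geq1$ for $x\neq1$. We set
$$\cC=w^{-1}(1),\qquad b=\#(E\backslash\cC).$$
The types in~$\cC$ are called {\it minimal}. One can always arrange that $\cC\neq\emptyset$ by replacing~$H$ with a power. The height is {\it balanced} if the images of the minimal types generate~$N$.

Give each~$\Lambda_v$ the probability measure proportional to~$H_v^{-1}$. The {\it Tamagawa measure}~$\tau_H$ on $\prod_v\Lambda_v$ is the multiple of the product measure whose total mass is
$$\lim_{s\to1^+}(s-1)^b\prod_v\bigg(\frac1{\#N}\sum_{\varphi_v\in\Lambda_v}H_v(\varphi_v)^{-s}\bigg)>0.$$
For almost every family~$(\varphi_v)_v$, all but finitely many types lie in $\cC\cup\{1\}$.

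A local lift is a section over~$\Gamma_v$ of the projection $\Pi_\pi:=E\times_{E_0}\Gamma\to\Gamma$. So a class $\beta\in H^2(\Pi_\pi,\overline k^\times)$ has local invariants $\inv_v(\varphi_v^*\beta)\in\QQ/\ZZ$. Consider the classes for which, at almost all~$v$, these invariants vanish whenever the type of~$\varphi_v$ lies in $\cC\cup\{1\}$. Modulo the image of~$\Br(k)$, they form the {\it partially unramified Brauer group}~$\Br_\cC$.

A {\it local condition} is a subset $W\subset\prod_{v\in S}\Lambda_v$ which is stable under conjugation by~$N^S$. Let~$W^{\Br}$ be the set of families~$(\varphi_v)_v$ which satisfy~$W$, have almost all types in $\cC\cup\{1\}$, and satisfy $\sum_v\inv_v(\varphi_v^*\beta)=0$ for every $\beta\in\Br_\cC$. For a balanced height, we set
$$c(H,W)=\frac{\#\Br_\cC\cdot\,\tau_H(W^{\Br})}{\#\Hom(N,\mu)^E\cdot(b-1)!}.$$

\begin{conj}[{\cite[Conjectures 9.1 and 9.10]{LS}}]\label{conjLS}
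Suppose that~$\pi$ has a lift and that~$H$ is balanced. After removing a thin set of lifts, one has for every local condition~$W$ that
\begin{equation}\label{formula}
\frac1{\#N}\,\#\{\varphi\mid(\varphi|_{\Gamma_v})_{v\in S}\in W,\ H(\varphi)\leq X\}=\big(c(H,W)+o(1)\big)X(\log X)^{b-1}.
\end{equation}
\end{conj}

\subsection{Nilpotent groups}
From now on,~$G$ is nilpotent. Then there exist chains
\begin{equation}\label{chain}
N=N_0\supset N_1\supset\dots\supset N_m=1
\end{equation}
of normal subgroups of~$G$ whose successive quotients have prime order. In any such chain, $N_{i-1}/N_i$ is central in~$G/N_i$. We say that a type has {\it level}~$i$ if its image lies in~$N_{i-1}$ but not in~$N_i$.

\begin{mydef}
A height is \emph{centrally balanced} if, for some chain~\eqref{chain}, there is a minimal type of every level $1,\dots,m$.
\end{mydef}

The norm of the product of the ramified primes is always centrally balanced, because all non-trivial types are minimal for it. Our main result is the following.

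\begin{thm}\label{main}
Let~$G$ be nilpotent and let~$H$ be centrally balanced. For every local condition~$W$, Formula~\eqref{formula} holds when~$\varphi$ runs over the generic lifts, and also when it runs over the regular lifts. If some lift satisfies~$W$, then $c(H,W)>0$.
\end{thm}

In particular, Conjecture~\ref{conjLS} is true for every nilpotent group over every number field, when one orders by the product of the ramified primes. For cyclotomic~$\pi$ which admit a lift, this also gives the asymptotic formula conjectured by Koymans and Pagano \cite[Conjecture 1.4]{KP2}, with the orbits taken for the action on~$N(-1)$ used here. We draw two further consequences.

\begin{cor}\label{maincor}
Let $G\neq1$ be a finite nilpotent group and let~$k$ be a number field.
\begin{enumerate}
\item The number of Galois extensions of~$k$ with group~$G$, for which the product of the ramified primes has norm at most~$X$, is asymptotic to $cX(\log X)^{b^*-1}$ for some $c>0$. Here~$b^*$ is the largest number of $E$-orbits on $N(-1)-\{1\}$, among the pairs $(N,\pi)$ such that~$\pi$ factors through $\Gal(k(\mu)/k)$ and has a lift.
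\item Suppose that~$G$ is the group of unitriangular matrices of any size over any finite field. Then Galois $G$-extensions of~$k$, ordered by the discriminant, satisfy Conjecture~\ref{conjLS}, and no field needs to be removed.
\end{enumerate}
\end{cor}

The conjecture of Miller and Santens \cite[Conjecture 1.1]{MS} follows from Part~(2) and from their evaluation of the constant \cite[Section 2]{MS}.

We do not prove Conjecture~\ref{conjLS} for balanced heights which are not centrally balanced. However, the following bound holds with no assumption on the height.

\begin{thm}\label{upper}
Let~$G$ be nilpotent, let~$H$ be any height and let $\varepsilon>0$. The number of generic lifts of height at most~$X$ is $O(X(\log X)^{b-1+\varepsilon})$.
\end{thm}

The proof of Theorem~\ref{main} goes along the chain~\eqref{chain}. At each step we apply the Poisson formula on $H^1(k,\ZZ/p\ZZ)$, as is done for abelian groups in \cite{FLN,AO,DY1}. An induction along cyclic quotients also underlies the theorem of Harpaz and Wittenberg~\cite{HW} on the Brauer--Manin obstruction for these groups. The dual terms which survive a step are not yet Brauer classes of~$BG$. They are classes in a relative Brauer group, whose values are close relatives of Kim's arithmetic Chern--Simons invariants~\cite{Kim}. The remaining dual terms cancel, provided that a large prime is ramified at the level in question.

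It is therefore necessary to bound the number of lifts for which some level has no large prime, and to do so with a loss of less than one power of $\log X$. For this, we describe lifts by their values on inertia generators, following Koymans and Pagano~\cite{KP1}, and we use the idea of Smith~\cite{Smith} that alternating sums over cubes of primes are governed by Frobenius elements. Since only an upper bound is required, we may give up the local conditions at a bounded number of primes. This removes any need for higher reciprocity laws.

In Section~\ref{secBrauer} we study relative Brauer groups, in Section~\ref{secUpper} we establish the upper bounds, and in Section~\ref{secHarmonic} we carry out the harmonic analysis.

\section{Relative Brauer groups}\label{secBrauer}
We introduce the groups which index the main terms of Section~\ref{secHarmonic}. Every profinite group below comes with a homomorphism to $\Gal(k(\mu)/k)$, through which it acts on~$\mu$, and all maps respect these homomorphisms. Cohomology is written additively, and has coefficients in~$\mu$ unless indicated otherwise. We put $M^\vee=\Hom(M,\mu)$ and $e(t)=\exp(2\pi it)$. The signs~$\pm$ depend only on conventions.

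\subsection{Definition and first properties}
\subsubsection{}
Let $\Pi\to\Delta$ be a surjection of profinite groups with kernel~$M$. Inflation embeds the cochain complex $C^\bullet(\Delta)$ into $C^\bullet(\Pi)$.

\begin{mydef}
We set $B(\Pi/\Delta)=H^2\big(C^\bullet(\Pi)/C^\bullet(\Delta)\big)$.
\end{mydef}

Thus a class is represented by a $2$-cochain on~$\Pi$ whose coboundary comes from~$\Delta$. The construction is contravariant for commutative squares, and inner automorphisms act trivially. There is an exact sequence
\begin{equation}\label{les}
H^2(\Delta)\to H^2(\Pi)\to B(\Pi/\Delta)\to H^3(\Delta).
\end{equation}
The quotient complex computes the hypercohomology of~$\Delta$ with coefficients in the truncation $\mathsf M=\tau_{\geq1}R\Gamma(M,\mu)$. Hence its first cohomology group is $(M^\vee)^\Delta$, and we have an exact sequence
\begin{equation}\label{hs}
0\to H^1(\Delta,M^\vee)\to B(\Pi/\Delta)\to H^2(M).
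\end{equation}
If~$M$ is finite, then $B(\Pi/\Delta)$ is killed by~$(\#M)^2$. If moreover~$\Delta$ is topologically finitely generated, as are the quotients of~$E$, then $B(\Pi/\Delta)$ is finite. If~$M$ is procyclic, then $H^2(M)=0$ because~$\mu$ is divisible, and so $B(\Pi/\Delta)=H^1(\Delta,M^\vee)$.

\begin{lem}\label{twolifts}
Suppose that~$M$ is procyclic, and let the cochain~$\gamma$ represent $\rho\in B(\Pi/\Delta)=H^1(\Delta,M^\vee)$. Let $f,f':T\to\Pi$ be homomorphisms with the same composite to~$\Delta$, and let $t=f'f^{-1}\in Z^1(T,M)$. Then $f'^*\gamma-f^*\gamma$ is a cocycle of class $\pm\rho\cup t$.
\end{lem}

\begin{proof}
We pull back to $\Pi\times_\Delta T$, which~$f$ identifies with $M\rtimes T$. Let $\varpi:M\rtimes T\to M$ be the projection, which is a $1$-cocycle. The cocycle $\rho\cup\varpi$ has the class $\pm\rho$ in $B(M\rtimes T/T)=H^1(T,M^\vee)$. So~$\gamma$ equals $\pm\rho\cup\varpi$, up to a coboundary and a cochain coming from~$T$. Neither of these affects the class of the difference. The pullbacks of~$\varpi$ by the two sections are~$t$ and~$0$.
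\end{proof}

\subsubsection{}
We describe the effect of a base change. Suppose that~$M$ is finite. Let $\Delta'\to\Delta$ be a surjection with kernel~$K$, and put $\Pi'=\Pi\times_\Delta\Delta'$. This group contains $M\times K$. For $\beta\in B(\Pi'/\Delta')$, we denote by $\res\beta$ the second component of its restriction to
$$B(M\times K/K)=H^2(M)\oplus\Hom(K,M^\vee).$$

\begin{lem}\label{inflation}
The sequence
$$0\to B(\Pi/\Delta)\to B(\Pi'/\Delta')\xrightarrow{\res}\Hom(K,M^\vee)^{\Delta'}$$
is exact. In particular, $K_\beta:=\ker(\res\beta)$ is normal in~$\Delta'$, and~$\beta$ comes from the base change to $\Delta'/K_\beta$.
\end{lem}

\begin{proof}
The group $B(\Pi'/\Delta')$ is the second hypercohomology group of~$\Delta$ with coefficients in $R\Gamma(K,\mathsf M)$. The complex~$\mathsf M$ has no cohomology below degree~$1$, and~$K$ acts trivially on it. So the cone of $\mathsf M\to R\Gamma(K,\mathsf M)$ has no cohomology below degree~$2$, and its cohomology in degree~$2$ is $\Hom(K,M^\vee)$. The long exact sequence gives the first claim. The last claim is the first one applied to $\Delta'\to\Delta'/K_\beta$.
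\end{proof}

\subsubsection{}
We define residues, as is done for the Brauer group of~$BG$ in~\cite{LS}. Suppose again that~$M$ is finite. Let $x\in M(-1)=\Hom(\hmu,M)$ and let $\Pi_x\subset\Pi$ be its stabilizer. The homomorphism
\begin{equation}\label{sector}
\hmu\rtimes\Pi_x\to\Pi,\qquad(t,s)\mapsto x(t)s,
\end{equation}
lies over $\Pi_x\to\Delta$.

\begin{mydef}
The \emph{residue} of $\beta\in B(\Pi/\Delta)$ at~$x$ is its pullback
$$\partial_x\beta\in B(\hmu\rtimes\Pi_x/\Pi_x)=H^1(\Pi_x,\hmu^\vee)\subset\Hom(\Pi_x,\QQ/\ZZ).$$
\end{mydef}

One has $\partial_1\beta=0$ and $\partial_{hx}\beta(hsh^{-1})=\partial_x\beta(s)$ for $h\in\Pi$. In the situation of Lemma~\ref{inflation}, the group~$K$ stabilizes every~$x$, and functoriality gives
\begin{equation}\label{resK}
\partial_x\beta(\kappa)=\pm(\res\beta)(\kappa)\circ x\qquad(\kappa\in K).
\end{equation}
For a $\Pi$-stable subset $\cC'\subset M(-1)$, we define a function on~$\Delta$ by
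$$t_{\beta,\cC'}(\delta)=\frac1{\#M}\sum_{x\in\cC'}\ \sum_{s\in\Pi_x,\ s\mapsto\delta}e(\partial_x\beta(s)).$$

\begin{lem}\label{character}
The function $t_{\beta,\cC'}$ is the character of a representation of~$\Delta$, whose dimension and whose image have size bounded in terms of~$\#M$. Its mean value is the number of orbits in~$\cC'$ at which~$\beta$ has residue zero.
\end{lem}

\begin{proof}
Choose one~$x$ in each orbit, induce $e(\partial_x\beta)$ from~$\Pi_x$ to~$\Pi$, and take the direct sum. This is a monomial representation of dimension~$\#\cC'$, whose non-zero entries are roots of unity of order dividing~$(\#M)^2$. Our function is the character of its space of $M$-invariants. The second claim is Frobenius reciprocity.
\end{proof}

\subsection{Evaluation}
We now evaluate relative classes at local lifts.

\subsubsection{}
Let $M\subset N$ be normal in~$G$ and let $\psi:\Gamma\to G/M$ be a homomorphism which reduces to~$\pi$. We regard it as a map to~$E/M$, and call it {\it generic} if this map is surjective. Put $\Pi_\psi=E\times_{E/M}\Gamma$. The local lifts $\varphi_v:\Gamma_v\to G$ of~$\psi$ are the sections of $\Pi_\psi\to\Gamma$ over~$\Gamma_v$. An {\it adelic lift} of~$\psi$ is a family $\bphi=(\varphi_v)_v$ of local lifts, almost all unramified.

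By Tate's theorem, $H^3(\Gamma,\overline k^\times)=0$ \cite[Chapter VIII, \S3]{NSW}. The quotient of~$\overline k^\times$ by its torsion is uniquely divisible, so also $H^3(\Gamma)=0$. By~\eqref{les}, every $\beta\in B(\Pi_\psi/\Gamma)$ therefore comes from some $\widetilde\beta\in H^2(\Pi_\psi)$. We set
$$\langle\beta,\bphi\rangle=\sum_v\inv_v(\varphi_v^*\widetilde\beta).$$
The sum is finite, since~$\widetilde\beta$ comes from a finite quotient. It does not depend on~$\widetilde\beta$, by the reciprocity law. If the cochain~$\gamma$ represents~$\beta$, then the invariants at two local lifts $\varphi_v',\varphi_v$ differ by $\inv_v(\varphi_v'^*\gamma-\varphi_v^*\gamma)$.

\subsubsection{}
Fix a generator~$\iota$ of~$\hmu$. Let $v\notin S$ and let $\sigma\in\Gamma_v$ be a Frobenius element. All local lifts factor through the quotient $T_v=\hmu\rtimes\langle\sigma\rangle$ of~$\Gamma_v$. The kernel of $\Gamma_v\to T_v$ has order prime to~$n$, so that
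$$H^2(\Gamma_v)=H^2(T_v)=H^1(\langle\sigma\rangle,\hmu^\vee).$$
For $\rho\in\Hom(T_v,\hmu^\vee)$ and $t\in Z^1(T_v,\hmu)$, this gives the usual formulas for the tame symbol:
\begin{equation}\label{tame}
\inv_v(\rho\cup t)=\begin{cases}\pm\rho(\sigma)&\text{if }\rho(\iota)=0\text{ and }t(\iota)=\iota,\\ \pm\rho(\iota)&\text{if }t(\iota)=1\text{ and }t(\sigma)=\iota.\end{cases}
\end{equation}

\begin{lem}\label{local}
Let~$\Delta$ be a quotient of~$\Gamma$ through which $\Gamma\to E/M$ factors, and which is unramified at $v\notin S$. Put $\Pi=E\times_{E/M}\Delta$ and let $\beta\in B(\Pi/\Delta)\subset B(\Pi_\psi/\Gamma)$. There exists $c_v\in\QQ/\ZZ$ such that
$$\inv_v(\varphi_v^*\widetilde\beta)=c_v\pm\partial_x\beta(\varphi_v(\sigma))$$
for every local lift~$\varphi_v$ of~$\psi$ and every Frobenius element~$\sigma$, where~$x$ is the type of~$\varphi_v$.
\end{lem}

\begin{proof}
Represent~$\beta$ by a cochain on~$\Pi$. The difference of its pullbacks by two unramified lifts is a cocycle coming from $\langle\sigma\rangle\cong\widehat\ZZ$, and hence a coboundary. So all unramified lifts have the same invariant~$c_v$.

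In general, put $s=\varphi_v(\sigma)\in\Pi_x$. Define $f,f':T_v\to\hmu\rtimes\Pi_x$ by $f(\sigma)=f'(\sigma)=s$, $f(\iota)=1$ and $f'(\iota)=\iota$. Their composites with~\eqref{sector} are an unramified lift and~$\varphi_v$, respectively. The claim follows from Lemma~\ref{twolifts} and the first case of~\eqref{tame}.
\end{proof}

From now on, we normalize the residues so that the sign in Lemma~\ref{local} is~$+$.

\begin{lem}\label{BrC}
If~$H$ is balanced, then $\Br_\cC=\{\beta\in B(E/E_0)\mid\partial_x\beta=0\text{ for all }x\in\cC\}$. In particular, this group is finite.
\end{lem}

\begin{proof}
The integer~$n$ is invertible on $\overline k^\times/\mu$. So the group $B(\Pi_\pi/\Gamma)$ does not change if we replace~$\mu$ by~$\overline k^\times$, and by~\eqref{les} it is the quotient of $H^2(\Pi_\pi,\overline k^\times)$ by the image of~$\Br(k)$. By Lemma~\ref{inflation}, each of its elements~$\beta$ comes from a quotient of~$\Gamma$ which is unramified almost everywhere. Lemma~\ref{local} and the Chebotarev theorem then show that $\beta\in\Br_\cC$ if and only if $\partial_x\beta=0$ for all $x\in\cC$. In this case~\eqref{resK} gives $\res\beta=0$, because~$\cC$ generates~$N$. Hence $\beta\in B(E/E_0)$.
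\end{proof}

\section{Upper bounds}\label{secUpper}
In this section the height is arbitrary. We fix a small $\varepsilon>0$ and a large~$A$. For large~$X$, we set
$$\cL=\log X,\qquad y=\exp(\cL^\varepsilon).$$
A finite place is {\it large} if $q_v>y$. The letters $\fm,\fn,\fr$ stand for squarefree ideals prime to~$S$, and~$\omega$ counts prime factors. Implied constants may depend on all the fixed data. However, those in the expressions $\cL^{O(1)}$, $\cL^{O(\varepsilon)}$ and~$O(1)^r$ depend only on $k$, $S$ and~$G$.

Our goal is the following statement. Theorem~\ref{upper} is its case $\cC'=\cC$.

\begin{prop}\label{missing}
Let $\cC'\subset\cC$ be a union of~$b'$ orbits. The number of generic lifts of height at most~$X$, for which no large place has its type in $\cC-\cC'$, is $\ll X\cL^{b'-1+O(\varepsilon)}$.
\end{prop}

\subsection{Analytic preliminaries}
By the {\it trivial bound} we mean the estimate obtained from the inequality $1\ll X/\Nm\fm$ for $\Nm\fm\ll X$, together with $\sum_{\Nm\fm\leq X^3}O(1)^{\omega(\fm)}/\Nm\fm\ll\cL^{O(1)}$.

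\subsubsection{}
We need the Chebotarev theorem for fields which vary. Fix an integer~$D$, sufficiently large in terms of~$n$. We call~$\fm$ {\it good} if
\begin{equation}\label{cheb}
\Big|\sum_{q_v\leq t}\chi(\Frob_v)\Big|\leq t\cL^{-A}\qquad(t\geq y)
\end{equation}
for every non-trivial irreducible character~$\chi$ of every Galois extension of~$k$ of degree at most~$D$ which is unramified outside~$S$ and~$\fm$. Ramified places are left out of the sum. Otherwise we call~$\fm$ {\it bad}. A multiple of a bad ideal is bad.

\begin{lem}\label{bad}
For all fixed $C,A'>0$, one has
$$\sum_{\fm\text{ bad},\ \Nm\fm\leq X^3}\frac{C^{\omega(\fm)}}{\Nm\fm}\ll\cL^{-A'}.$$
\end{lem}

\begin{proof}
Let~$\chi$ violate~\eqref{cheb}. Let~$k'$ be the field cut out by~$\chi$, and let $\fr\mid\fm$ be the product of its ramified primes outside~$S$. Its absolute discriminant satisfies $d_{k'}\ll\Nm\fr^D$. Regarding~$\chi$ as a character of $\Gal(k'/k)$ changes the sum by~$O(\cL)$.

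Fix $A''>0$, and suppose first that $\Nm\fr\leq\cL^{A''}$. By the effective Chebotarev theorem~\cite{LO}, the sum is $\ll t^{\beta_0}+t\exp(-c\sqrt{\log t})$ for some $c>0$, where~$\beta_0$ is a possible exceptional zero of~$\zeta_{k'}$. The theorems of Stark~\cite{Stark} and Siegel give $1-\beta_0\gg_\delta d_{k'}^{-\delta}$ for every $\delta>0$, so that $1-\beta_0\gg\cL^{-\varepsilon/2}$. Then~\eqref{cheb} holds for large~$X$, a contradiction. Hence $\Nm\fr>\cL^{A''}$.

We use a theorem of Lemke Oliver and Smith \cite[Theorem 1.9]{LOS}. For $0<\eta<1$, all but $O(Y^{2\eta})$ of the non-trivial Galois extensions $k'/k$ of degree at most~$D$ with $d_{k'}\leq Y$ have the following property: for every faithful irreducible character and every $t\geq(\log d_{k'})^{2+D/(2\eta)}$, the sum in~\eqref{cheb} is at most $t\exp(-c\sqrt{\log t})$, where $c=c(k,D,\eta)>0$. Take $\eta=1/(8D)$. Since $\log d_{k'}\ll\cL$, our field is one of the exceptions, and there are $O(R^{1/4})$ exceptions with $\Nm\fr\leq R$. So the sum of $C^{\omega(\fr)}/\Nm\fr$ over the possible~$\fr$ is $\ll\cL^{-A''/2}$. The sum over $\fm/\fr$ contributes a factor $O(\cL^C)$, and it remains to take~$A''$ large.
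\end{proof}

\subsubsection{}
The next lemma will bound our main terms. Consider the ideals~$\fm$ equipped with a non-trivial type~$x_v$ for every $v\mid\fm$, such that at most~$n^2$ large places have a minimal type. Put $H(\fm)=\prod_{v\mid\fm}q_v^{w(x_v)}$.

\begin{lem}\label{mean}
Let $a\geq0$. For each such~$\fm$, let~$f_\fm$ be a non-negative function on the large places. Suppose that $f_\fm\ll1$ and $\sum_{y<q_v\leq X^2}f_\fm(v)/q_v\leq a\log\cL+O(1)$, uniformly in~$\fm$. For $X'\asymp X$, one has
$$\sum_\fm\ \sum_{\Nm\fn\leq X'/H(\fm)}\ \prod_{v\mid\fn}f_\fm(v)\ll X\cL^{a-1+O(\varepsilon)},$$
where~$\fn$ runs over the squarefree products of large places.
\end{lem}

\begin{proof}
Put $Y=X'/H(\fm)$, which we may assume to be at least~$1$. By the standard bound for non-negative multiplicative functions \cite[Theorem III.3.5]{Tenenbaum}, the inner sum is $\ll\cL^aY/\log(2Y)$. We sum over the large places of~$\fm$ of minimal type, one at a time, using
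$$\sum_{q_v\leq Y}\frac1{q_v\log(2Y/q_v)}\ll\frac{\log\cL}{\log(2Y)}\qquad(1\leq Y\leq X').$$
This costs a factor $O((\log\cL)^{n^2})$, and leaves the ideals~$\fm$ with no such place. For these, the Euler product gives $\sum_\fm H(\fm)^{-1+1/\log y}\ll\cL^{O(\varepsilon)}$. Finally, one has $H(\fm)^{-1/\log y}/\log(2Y)\ll1/\cL$, as one sees by treating the ranges $H(\fm)\leq\sqrt X$ and $H(\fm)>\sqrt X$ separately.
\end{proof}

\subsection{Presentations}
We describe lifts by their values on generators of inertia groups.

\subsubsection{}
Let~$V$ be the set of places $v\notin S$ with $q_v\leq X^2$. Let~$\Gamma_V$ be the product, over the primes $p\mid n$, of the Galois groups of the maximal pro-$p$ extensions of~$k$ unramified outside $S\cup V$. For $v\in V$, let $\iota_v,\sigma_v\in\Gamma_V$ be the images of $\iota,\sigma\in T_v$. The following is a form of the presentations of Shafarevich and Koch \cite[Chapter 11]{Koch}.

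\begin{lem}\label{presentation}
There is an integer~$d$, independent of~$X$, with the following property. Let~$F$ be the product, over $p\mid n$, of the free pro-$p$ groups on generators~$t_v$ $(v\in V)$ and $u_1,\dots,u_d$. There is a surjection $F\to\Gamma_V$ with $t_v\mapsto\iota_v$, whose kernel is normally generated by~$d$ elements $\rho_1,\dots,\rho_d$ together with the elements
$$r_v=s_vt_vs_v^{-1}t_v^{-q_v}\qquad(v\in V),$$
where $s_v\in F$ is a preimage of~$\sigma_v$.
\end{lem}

\begin{proof}
We treat each prime~$p$ separately. In this proof, cohomology has coefficients in $\ZZ/p\ZZ$. The quotient of~$\Gamma_V$ by the normal closure of the~$\iota_v$ does not depend on~$V$ and is finitely generated. So a surjection exists with a bounded number of extra generators. Let~$R$ be its kernel. The number of extra relations needed is the dimension of the space $\mathcal V\subset H^1(R)^F$ of homomorphisms which kill all~$r_v$. Consider the exact sequence
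$$0\to H^1(\Gamma_V)\to H^1(F)\to H^1(R)^F\to H^2(\Gamma_V).$$

The image in $H^2(\Gamma_V)$ of an element of~$\mathcal V$ is trivial at each $v\in V$, because~$r_v$ is the defining relation of the tame quotient of~$\Gamma_v$. The group $H^2(\Gamma_V)$ embeds in the second cohomology of the maximal extension unramified outside $S\cup V$. By Poitou--Tate duality \cite[Theorem 8.6.7]{NSW}, the classes there which are trivial at all places of $S\cup V$ are dual to a subgroup of $k^\times/k^{\times p}$ whose elements have all valuations divisible by~$p$. This subgroup has bounded order, and so has $\bigoplus_{v\in S}H^2(\Gamma_v)$. Hence the image of~$\mathcal V$ has bounded dimension.

Let~$\ell$ be the number of $v\in V$ with $q_v\equiv1\pmod p$. A character of~$F$ which kills~$r_v$ also kills~$t_v$, unless $q_v\equiv1\pmod p$. So the characters killing all~$r_v$ form a space of dimension at most $\ell+O(1)$. On the other hand, the ray class group of modulus $\prod_{v\in V}v$ contains the quotient of $\prod_{v\in V}\FF_{q_v}^\times$ by the units, so that $\dim H^1(\Gamma_V)\geq\ell-O(1)$. Hence the kernel of $\mathcal V\to H^2(\Gamma_V)$ has bounded dimension as well.
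\end{proof}

\subsubsection{}
A {\it marked place} is a pair $\bv=(v,\kappa)\in V\times F$. We write $t_\bv,s_\bv,r_\bv$ for the conjugates of $t_v,s_v,r_v$ by~$\kappa$. If each~$t_v$ is replaced by a conjugate, the resulting family still generates~$F$, and hence is still a basis.

Suppose that we attach {\it labels} in~$G$ to $u_1,\dots,u_d$ and to some marked places with distinct underlying places. Then there is a unique homomorphism $F\to G$ which sends the elements~$u_i$ and~$t_\bv$ to their labels and kills the remaining~$t_v$. The same is true with~$G$ replaced by any finite nilpotent group whose order divides a power of~$n$. We identify~$N(-1)$ with~$N$ by evaluating at~$\iota$.

A {\it base} consists of labels in~$G$ for $u_1,\dots,u_d$, and of a mark and a label in $N-\{1\}$ for each place dividing some ideal~$\fm$. Let $M\subset N$ be normal in~$G$. A base defines a homomorphism $\psi:F\to G/M$, which does not change when we label further places by elements of~$M$. We call the base {\it $M$-admissible} if~$\psi$ factors through~$\Gamma_V$, reduces to~$\pi$ and is generic.

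Fix a large $A_0$. The number~$A$ will be chosen large in terms of~$A_0$. A {\it cell} is a set
$$P=\{v\mid t<q_v\leq t(1+\cL^{-A_0})\},\qquad t=y(1+\cL^{-A_0})^i\ll X,\quad i\in\ZZ_{\geq0}.$$
By the prime ideal theorem, $\#P\asymp t\cL^{-A_0}/\log t$. The symbol~$\EE$ denotes an average, for the uniform measure on cells and the Haar measure on marks.

\subsection{Cubes}
In this subsection we prove the estimate which makes Frobenius elements equidistribute. Let $M=M_1\supset M_2\supset\cdots$ be the lower central series of~$M$, and put $M_0=G$. Fix $1\leq j\leq n$. Throughout the subsection we work modulo~$M_{j+1}$.

\subsubsection{}
We recall the Host--Kra groups (see \cite[Section 1.6]{Tao}). A {\it cube} on a finite set~$J_0$ is a family $(g_I)_{I\subset J_0}$ of elements of $G/M_{j+1}$. Its {\it top} is~$g_{J_0}$. For $J\subset J_0$, let~$g^{[J]}$ be the cube with value~$g$ at the sets $I\supset J$ and with value~$1$ elsewhere. Let~$\cK(J_0)$ be the group generated by the~$g^{[J]}$ with $g\in M_{\#J}$, and let $\cK^+(J_0)$ be the subgroup generated by those with $g\in M_{\#J+1}$. One has
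\begin{equation}\label{comm}
[g^{[J]},h^{[J']}]=[g,h]^{[J\cup J']}.
\end{equation}
Thus~$\cK^+(J_0)$ is normal in~$\cK(J_0)$. Fix a total order on the subsets of~$J_0$ which refines inclusion. By~\eqref{comm}, an element of either group can be collected into an ordered product with one generator for each~$J$. Reading off the values of the cube in this order, we obtain the following.

\begin{lem}\label{corner}
Suppose that all values of a cube other than the top are trivial. If the cube lies in~$\cK(J_0)$, then its top lies in~$M_{\#J_0}$. If it lies in~$\cK^+(J_0)$, then its top lies in~$M_{\#J_0+1}$.
\end{lem}

In particular, an element of $\cK(\{0,\dots,j\})$ is determined by its values away from the top.

Now take $J_0=\{1,\dots,j\}$ and put $Q=\cK(J_0)/\cK^+(J_0)$. By Lemma~\ref{corner}, the map $a\mapsto a^{[J_0]}$ identifies $M_j/M_{j+1}$ with a subgroup of~$Q$. For $l\in J_0$, the map $(g_I)_I\mapsto(g_{I-\{l\}})_I$ kills~$g^{[J]}$ if $l\in J$, and fixes it otherwise. It induces an idempotent endomorphism~$\pr_l$ of~$Q$, and hence a decomposition
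$$Q=U_l\rtimes Q_l,\qquad U_l=\ker(\pr_l),\quad Q_l=\pr_l(Q).$$
The group~$U_l$ is generated by the~$g^{[J]}$ with $l\in J$. It contains $M_j/M_{j+1}$, and it is abelian by~\eqref{comm}, since $\#J+\#J'>\#(J\cup J')$ when~$J$ and~$J'$ meet.

\subsubsection{}\label{data}
We fix the following data:
\begin{itemize}
\item an $M$-admissible base, with ideal~$\fm$;
\item distinct cells $P_0,\dots,P_j$ which contain no divisor of~$\fm$, and elements $h_0,\dots,h_j\in M$;
\item some further marked places, outside~$\fm$ and these cells, with labels in~$M$.
\end{itemize}
For $\bv=(\bv_0,\dots,\bv_j)\in\prod_l(P_l\times F)$, let $\varphi_\bv:F\to G$ be the homomorphism defined by these data, with~$\bv_l$ labelled by~$h_l$. The class of $\varphi_\bv(r_{\bv_l})$ modulo~$M_2$ is determined by $h_l$, $q_{v_l}$ and $\psi(s_{\bv_l})$, so it depends only on~$\bv_l$.

A {\it cylinder function} is a product $c_0(\bv)\cdots c_j(\bv)$, where $|c_l|\leq1$ and~$c_l$ does not depend on~$\bv_l$. A product of cylinder functions is again one.

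\begin{lem}\label{cylinder}
Let $s\in F$ be fixed. Any function of $\varphi_\bv(s)\in G/M_{j+1}$ which is bounded by~$1$ is a sum of~$O(1)$ cylinder functions.
\end{lem}

\begin{proof}
For $I\subset\{0,\dots,j\}$, define~$\varphi_I$ like~$\varphi_\bv$, but omitting the places~$\bv_l$ with $l\notin I$. The homomorphism $(\varphi_I)_I$ sends~$t_{\bv_l}$ to $h_l^{[\{l\}]}$ and the other generators to constant cubes, so it has values in $\cK(\{0,\dots,j\})$. Therefore $\varphi_\bv(s)$ is determined by the values $\varphi_I(s)$ for the proper subsets~$I$. Each of these is independent of one of the variables. We sum over their possible values.
\end{proof}

\begin{prop}\label{multilinear}
Let~$\lambda$ be a character of $M_j/M_{j+1}$ which is non-trivial on some iterated commutator $[h_1',\dots,h_j']$, where~$h_l'$ is conjugate to~$h_l$ in~$G$. Let $f:G\to\CC$ satisfy $|f|\leq1$ and $f(ag)=\lambda(a)f(g)$ for $a\in M_j$. Let~$c$ be a cylinder function which vanishes unless $\varphi_\bv(r_{\bv_l})\in M_2$ for $l=1,\dots,j$. Then
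$$\big|\EE_\bv\,f(\varphi_\bv(s_{\bv_0}))c(\bv)\big|\ll O(1)^{\omega(\fm)}\big(\cL^{A_0+1-A}+\vartheta\big)^{2^{-j}}.$$
Here~$\vartheta$ is the proportion of the tuples $(v_l,v_l')_l\in\prod_{l=1}^jP_l^2$ for which the radical of $\fm\prod_lv_lv_l'$ is bad.
\end{prop}

\begin{proof}
Write $c=c_0\cdots c_j$. We may suppose that it is~$c_0$ which vanishes unless $\varphi_\bv(r_{\bv_l})\in M_2$ for $l\geq1$. We call a function $\theta:Q\to\CC$ {\it equivariant} if $|\theta|\leq1$ and $\theta(ag)=\lambda(a)\theta(g)$ for $a\in M_j/M_{j+1}$.

{\it Step 1: passage to~$Q$.} For $I\subset J_0=\{1,\dots,j\}$, let~$\varphi_I$ be obtained from~$\varphi_\bv$ by omitting the places~$\bv_l$ with $l\in J_0-I$. Let $\Psi_0:F\to Q$ be the reduction of $(\varphi_I)_I:F\to\cK(J_0)$. Constant cubes with values in~$M$ vanish in~$Q$. So~$\Psi_0$ sends the generators of the base to constant cubes, sends~$t_{\bv_l}$ to $h_l^{[\{l\}]}$ for $l\geq1$, and kills all other~$t_v$. In particular, it does not depend on~$\bv_0$.

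We split the average according to the values $\varphi_I(s_{\bv_0})$ for $I\neq J_0$. We split it further according to the values of~$\Psi_0$ at $\rho_1,\dots,\rho_d$, at the~$r_v$ with $v\mid\fm$, and at $r_{\bv_1},\dots,r_{\bv_j}$. There are $\ll O(1)^{\omega(\fm)}$ parts. The conditions of the first kind can be absorbed in $c_1,\dots,c_j$, and those of the second kind in~$c_0$. On each part, the cube $(\varphi_I(s_{\bv_0}))_I$ lies in a fixed coset of $M_j/M_{j+1}$, and this coset embeds in~$Q$. So we may replace $f(\varphi_\bv(s_{\bv_0}))$ by $\theta_0(\Psi_0(s_{\bv_0}))$, where~$\theta_0$ is equivariant and is supported on that coset. Let~$\Sigma_0$ be the resulting average.

{\it Step 2: the Cauchy--Schwarz inequality.} We introduce further marked places $\bv_l'\in P_l\times F$ with $v_l'\neq v_l$. Define $\Psi_l:F\to Q$ like~$\Psi_0$, except that~$t_{\bv_i'}$ is sent to the inverse of $h_i^{[\{i\}]}$ for $1\leq i\leq l$. We will construct averages
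$$\Sigma_l=\EE_{\bv,\bv_1',\dots,\bv_l'}\ \theta_l(\Psi_l(s_{\bv_0}))\,c_0^{(l)}\prod_{i>l}c_i^{(l)},\qquad|\Sigma_{l-1}|^2\ll|\Sigma_l|+\frac1{\#P_l}.$$
Here~$\theta_l$ is equivariant, and~$c_i^{(l)}$ is bounded by~$1$ and is independent of~$\bv_i$. Moreover, a point in the support of~$c_0^{(l)}$ gives a point in the support of~$c_0^{(l-1)}$, whether we keep~$\bv_l$ or~$\bv_l'$.

Write $\Psi_{l-1}=z\cdot\Psi^\flat$, where $\Psi^\flat=\pr_l\circ\Psi_{l-1}$. The homomorphism~$\Psi^\flat$ does not depend on~$\bv_l$, and $z:F\to U_l$ is a $1$-cocycle for the action through~$\Psi^\flat$. Let~$z'$ be the cocycle obtained with~$\bv_l'$ in place of~$\bv_l$. Since~$U_l$ is abelian, $zz'^{-1}\Psi^\flat$ is a homomorphism. Comparing the values on generators, we find that
\begin{equation}\label{doubling}
\Psi_l=zz'^{-1}\Psi^\flat.
\end{equation}
For $u\in U_l$ and $g\in Q_l$, expand $\theta_{l-1}(ug)=\sum_\chi\chi(u)\theta^\chi(g)$. Here~$\chi$ runs over the characters of~$U_l$ which extend~$\lambda$, and $|\theta^\chi|\leq1$. We keep the~$\chi$ whose contribution is largest. The factors $\theta^\chi(\Psi^\flat(s_{\bv_0}))$ and~$c_l^{(l-1)}$ do not depend on~$\bv_l$, so the Cauchy--Schwarz inequality gives
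$$|\Sigma_{l-1}|^2\ll\EE\,\Big|\EE_{\bv_l}\,\chi(z(s_{\bv_0}))\,c_0^{(l-1)}\prod_{i>l}c_i^{(l-1)}\Big|^2.$$
We expand the square and remove the terms with $v_l=v_l'$. By~\eqref{doubling}, we obtain an average~$\Sigma_l$ of the required form, with $\theta_l(ug)=\chi(u)$.

{\it Step 3: on the support of~$c_0^{(j)}$, the map~$\Psi_j$ factors through~$\Gamma_V$.} Suppose that an element $r\in F$ does not depend on~$\bv_l$, and that $\Psi_{l-1}(r)$ is constant on the support of~$c_0^{(l-1)}$. Then $z(r)=z'(r)$ on the support of~$c_0^{(l)}$. So $\Psi_l(r)=\pr_l(\Psi_{l-1}(r))$ there, and this is again constant.

If~$r$ is one of the~$\rho_i$, or is~$r_v$ with $v\mid\fm$, we conclude that $\Psi_j(r)=\pr_j\cdots\pr_1(\Psi_0(r))$. This is the class of the constant cube with value $\varphi_\emptyset(r)$. The value lies in~$M$, because the base is admissible. So $\Psi_j(r)=1$.

Next let $r=r_{\bv_i}$ with $i\geq1$. The same argument applies at every step $l\neq i$. At the step~$i$, one has $z'(r)=1$, so the value of~$r$ is unchanged. At that step,~$r_{\bv_i'}$ receives the inverse of the same constant value. Hence $\Psi_j(r_{\bv_i})$ and $\Psi_j(r_{\bv_i'})^{-1}$ are both obtained from $\Psi_0(r_{\bv_i})$ by applying all~$\pr_l$ with $l\neq i$. The result is the class of $\varphi_{\{i\}}(r_{\bv_i})^{[\{i\}]}$, which is trivial because $\varphi_{\{i\}}(r_{\bv_i})\in M_2$.

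For every other~$v$, the map~$\Psi_j$ kills~$t_v$, and hence~$r_v$. By Lemma~\ref{presentation}, it therefore defines a Galois extension of~$k$ of degree at most $\#Q\leq D$. This extension is unramified outside $S$, $\fm$ and the places $v_l,v_l'$ with $l\geq1$.

{\it Step 4: the average over~$\bv_0$.} The formulas which define~$\Psi_j$ also define a homomorphism $F\to\cK(J_0)$, all of whose components reduce to~$\psi$. As~$\psi$ is surjective, the image contains a conjugate of $h_l^{[\{l\}]}$ whose top is congruent to~$h_l'$ modulo~$M_2$. This conjugate is trivial at the sets not containing~$l$. So the iterated commutator of these~$j$ cubes is $a^{[J_0]}$, where $a=[h_1',\dots,h_j']$. Since $\lambda(a)\neq1$, the function~$\theta_j$ has mean zero on~$\Psi_j(F)$.

The only factor of~$\Sigma_j$ which depends on~$\bv_0$ is $\theta_j(\Psi_j(s_{\bv_0}))$. Its average over the mark of~$\bv_0$ is the value at~$\Frob_{v_0}$ of a bounded class function of mean zero. If the radical of $\fm\prod_lv_lv_l'$ is good, then the average over $v_0\in P_0$ is $\ll\cL^{A_0+1-A}$ by~\eqref{cheb}. Hence $\Sigma_j\ll\cL^{A_0+1-A}+\vartheta$, and the inequalities of Step~2 finish the proof.
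\end{proof}

\subsection{Proof of Proposition~\ref{missing}}
\subsubsection{}
We first arrange the lifts into boxes. Mark all places of~$V$, independently and at random. A lift of height at most~$X$ factors through~$\Gamma_V$, and is determined by its values at the~$u_i$ and by the labels $g_v=\varphi(t_\bv)\in N$. The label~$g_v$ lies in the orbit of the type at~$v$. Consider the labellings such that $\prod_vq_v^{w(g_v)}\ll X$ and no large place has a label in $\cC-\cC'$. It suffices to bound the expected number of those which define a generic lift. We regard a place with $g_v=1$ as unlabelled.

For a cell~$P$, one has $\sum_{v\in P}q_v^{-1}\ll\cL^{-A_0}$. By the trivial bound, there are $\ll X\cL^{O(1)-A_0}$ labellings with two labelled places in the same cell. We choose $A_0\geq2$ so that this is $\ll X/\cL$, and discard them.

Consider a remaining labelling. We call $g\in\cC'$ {\it frequent} if it is the label of at least~$n$ large places. Let~$M$ be the normal subgroup of~$G$ generated by the frequent elements. Let $v_1,\dots,v_r$ be the large places with frequent labels, in increasing order of norm, and let $g_1,\dots,g_r$ be their labels. For each frequent~$g$, the first~$n$ indices~$i$ with $g_i=g$ are called {\it pivots}. There are at most~$n^2$ pivots. The other labelled places, together with the labels of the~$u_i$, form a base. Its ideal~$\fm$ has at most~$n^2$ large places with a minimal label.

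The {\it box}~$\cB$ of the labelling is the set of labellings obtained by letting each~$v_i$ run over its cell~$P_i$. Distinct boxes are disjoint. As $(1+\cL^{-A_0})^r\leq2$, all their elements satisfy $\prod_vq_v^{w(g_v)}\leq X'$ for some $X'\asymp X$.

Fix a box and the marks on its base. Unless the base is $M$-admissible, no element of the box defines a generic lift. If it is, the expected number of elements which do so is at most
\begin{equation}\label{boxbound}
\#\cB\cdot\EE_{\bv_1,\dots,\bv_r}\prod_{i\text{ pivot}}\mathbf 1[\varphi(r_{\bv_i})\in M_2]\prod_{i\text{ not a pivot}}f_i(\varphi(s_{\bv_i})).
\end{equation}
Here $\varphi:F\to G$ is the homomorphism defined by the labels, and~$f_i$ is the indicator function of $\{s\in G\mid sg_is^{-1}=g_i^{q_{v_i}}\}$. It depends on~$v_i$ only through the class of~$q_{v_i}$ modulo~$n$. Note that at the pivots we have kept the relation only modulo~$M_2$.

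For a character~$\lambda$ of $M_j/M_{j+1}$, set
$$f_i^{j,\lambda}(s)=\frac1{\#M_j}\sum_{a\in M_j}\lambda(a)^{-1}f_i(as).$$
Then $\sum_\lambda f_i^{j,\lambda}=f_i^{j+1,1}$, and therefore
$$f_i=f_i^{1,1}+\sum_{j=1}^n\sum_{\lambda\neq1}f_i^{j,\lambda}.$$
We insert this in~\eqref{boxbound} and expand, obtaining~$O(1)^r$ terms. The {\it main term} is the one in which all factors are~$f_i^{1,1}$.

\subsubsection{}
We estimate the other terms. In such a term, choose a factor $f_{i_0}^{j,\lambda}$ with $\lambda\neq1$ and with~$j$ maximal. All factors are then functions on $G/M_{j+1}$. The group $M_j/M_{j+1}$ is generated by $j$-fold commutators of conjugates of frequent elements. As each frequent element has $n\geq j$ pivots, there are distinct pivots $i_1,\dots,i_j$ whose labels satisfy the hypothesis on~$\lambda$ in Proposition~\ref{multilinear}.

Fix all marked places other than $\bv_{i_0},\dots,\bv_{i_j}$. We are in the situation of Paragraph~\ref{data}. The conditions at the pivots are cylinder functions, and so is the condition that~$q_{v_{i_0}}$ lie in a given class modulo~$n$. By Lemma~\ref{cylinder}, the product of the factors at the non-pivots $i\neq i_0$ is a sum of~$O(1)^r$ cylinder functions. By Proposition~\ref{multilinear}, the terms other than the main one contribute
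\begin{equation}\label{boxerror}
\ll\#\cB\cdot O(1)^{r+\omega(\fm)}\big(\cL^{A_0+1-A}+\vartheta_\cB\big)^{2^{-n}}
\end{equation}
to~\eqref{boxbound}. Here~$\vartheta_\cB$ is the probability that the radical of $\fm\prod_{i\text{ pivot}}v_iv_i'$ is bad, for random $v_i,v_i'\in P_i$.

By the trivial bound, $\sum_\cB\#\cB\cdot O(1)^{r+\omega(\fm)}\ll X\cL^{O(1)}$. Using also $1/\#P_i\ll\cL^{A_0+1}/q_{v_i'}$, we get
$$\sum_\cB\#\cB\cdot\vartheta_\cB\ll X\cL^{n^2(A_0+1)}\sum_{\fr\text{ bad},\ \Nm\fr\leq X^3}\frac{O(1)^{\omega(\fr)}}{\Nm\fr}\ll X\cL^{-A}.$$
In the middle sum,~$\fr$ is the radical of the product of all labelled places and the~$v_i'$, and the last inequality is Lemma~\ref{bad}. By H\"older's inequality, the sum of~\eqref{boxerror} over all boxes is $\ll X/\cL$, once~$A$ is large enough.

\subsubsection{}
It remains to sum the main terms. The boxes with~$\fm$ bad contribute $\ll X/\cL$, by the trivial bound and Lemma~\ref{bad}. Fix~$M$ and an $M$-admissible base with~$\fm$ good. For a large place $v\nmid\fm$, put
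$$\delta(v)=\frac1{\#M}\,\#\{(g,s)\in(\cC'\cap M)\times G\mid sM=\psi(s_v),\ sgs^{-1}=g^{q_v}\},$$
and put $\delta(v)=0$ for $v\mid\fm$. Whatever the mark of~$v$, the number~$\delta(v)$ is the sum of the factors $f_i^{1,1}(\varphi(s_\bv))$ over the labels in $\cC'\cap M$. It is the value at~$\Frob_v$ of a class function, which factors through the image of~$\Gamma$ in $G/M\times(\ZZ/n\ZZ)^\times$. Since~$\psi$ is generic, the mean of this function is the average number of fixed points of an element of~$E$ on $\cC'\cap M$. This is the number of orbits, so it is at most~$b'$. By~\eqref{cheb} and partial summation,
$$\sum_{y<q_v\leq X^2}\frac{\delta(v)}{q_v}\leq b'\log\cL+O(1).$$

Write $\fn=v_1\cdots v_r$, and let~$\fr$ be the product of the places at the pivots. The sum of the main terms of the boxes with the given~$M$ and the given base is at most
$$\sum_{\Nm\fn\leq X'/H(\fm)}\ \sum_{\fr\mid\fn,\ \omega(\fr)\leq n^2}n^{\omega(\fr)}\prod_{v\mid\fn/\fr}\delta(v)\ll\sum_{\Nm\fn\leq X'/H(\fm)}\ \prod_{v\mid\fn}(\delta(v)+\varepsilon).$$
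The bound for $\sum\delta(v)/q_v$ is uniform in the marks of the base, and there are~$O(1)$ choices for~$M$ and for the labels of the~$u_i$. Lemma~\ref{mean} with $a=b'+\varepsilon$ now gives the total $\ll X\cL^{b'-1+O(\varepsilon)}$. This proves Proposition~\ref{missing}, and with it Theorem~\ref{upper}.\qed

\section{Harmonic analysis}\label{secHarmonic}
Suppose now that~$H$ is centrally balanced with respect to the chain~\eqref{chain}, and fix a local condition~$W$. We keep the notation $\cL,y,\varepsilon,A$ of Section~\ref{secUpper}.

\subsection{Interpolating sums}
We define sums which lead from the counting function to an adelic integral. Put
$$E_i=E/N_i,\qquad B_i=B(E/E_i),\qquad h_i=\#(N_i^\vee)^E,$$
and let~$\cC_i$ be the set of minimal types of level~$i$. The groups~$B_i$ are finite, and $B_m=0$.

For an adelic lift~$\bphi$ of~$\pi$, we set $\Phi(\bphi)=1$ if the following conditions hold, and $\Phi(\bphi)=0$ otherwise:
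\begin{itemize}
\item $\bphi$ satisfies~$W$, and $H(\bphi)\leq X$;
\item for every $i=1,\dots,m$, some large place has its type in~$\cC_i$.
\end{itemize}
The value $\Phi(\bphi)$ does not change when one component is conjugated by an element of~$N$. Outside~$S$, it depends only on the types.

Let $\psi:\Gamma\to G/N_i$ reduce to~$\pi$. We give each local lift of~$\psi$ the mass $1/\#N_i$. Where~$\psi$ is unramified, the unramified local lifts have total mass~$1$. So we obtain a measure on the set~$\mathcal A(\psi)$ of adelic lifts of~$\psi$. For $\beta\in B(\Pi_\psi/\Gamma)$, we set
$$I(\psi,\beta)=\int_{\mathcal A(\psi)}\Phi(\bphi)\,e(\langle\beta,\bphi\rangle)\,d\bphi.$$
We use the same notation for a class $\xi\in B_i$, which we pull back to $B(\Pi_\psi/\Gamma)$. If~$\Phi$ does not vanish on~$\mathcal A(\psi)$, then the inertia groups outside~$S$ generate~$N/N_i$, and so~$\psi$ is generic.

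\begin{mydef}
For $0\leq i\leq m$, we set
$$\mathcal S_i=\sum_{\psi}\sum_{\xi\in B_i}I(\psi,\xi),$$
where~$\psi$ runs over the homomorphisms $\Gamma\to G/N_i$ which reduce to~$\pi$.
\end{mydef}

Thus~$\mathcal S_m$ is the number of lifts with $\Phi=1$, while~$\mathcal S_0$ is a finite sum of adelic integrals. The next two subsections prove the following.

\begin{prop}\label{step}
Let $1\leq i\leq m$ and $p=[N_{i-1}:N_i]$. If~$A$ is large enough, then
$$\mathcal S_i=\frac{ph_i}{h_{i-1}}\,\mathcal S_{i-1}+O(X/\cL).$$
\end{prop}

\subsection{Poisson summation}
\subsubsection{}
Put $Z=N_{i-1}/N_i$. Fix $\overline\psi:\Gamma\to G/N_{i-1}$, reducing to~$\pi$, such that~$\Phi$ does not vanish on~$\mathcal A(\overline\psi)$. The other~$\overline\psi$ contribute to neither side of Proposition~\ref{step}. The homomorphism~$\overline\psi$ is generic, and it lifts to~$G/N_i$ everywhere locally. The map $H^2(\Gamma,Z)\to\prod_vH^2(\Gamma_v,Z)$ is injective, as one sees by restricting to~$k(\mu_p)$ and using the Hasse principle for the Brauer group. So~$\overline\psi$ has a lift $\psi_0:\Gamma\to G/N_i$, and all its lifts are the $\psi_0\eta$ with $\eta\in\Hom(\Gamma,Z)$.

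Put $\Pi=\Pi_{\overline\psi}$ and $\overline\Pi=\Pi/N_i$. The lift~$\psi_0$ identifies~$\overline\Pi$ with $Z\times\Gamma$. Let $\chi:\Pi\to Z$ be the resulting projection, whose kernel is~$\Pi_{\psi_0}$. The inclusions $C^\bullet(\Gamma)\subset C^\bullet(\overline\Pi)\subset C^\bullet(\Pi)$ give an exact sequence
\begin{multline}\label{triple}
0\to(Z^\vee)^\Gamma\to(N_{i-1}^\vee)^E\to(N_i^\vee)^E\to H^1(\Gamma,Z^\vee)\\
\xrightarrow{a\mapsto\chi\cup a}B(\Pi/\Gamma)\xrightarrow{\ \jmath\ }B(\Pi/\overline\Pi)\to H^3(Z\times\Gamma).
\end{multline}
Let~$K$ be the kernel of the surjection $\Gamma\to E_{i-1}$. It is also the kernel of the surjection $\overline\Pi\to E_i$. By Lemma~\ref{inflation}, we have inclusions $B_{i-1}\subset B(\Pi/\Gamma)$ and $B_i\subset B(\Pi/\overline\Pi)$. The same lemma shows that
$$\widetilde B(\overline\psi):=\jmath^{-1}(B_i)$$
consists of the classes~$\beta$ for which $\res\beta:K\to N_{i-1}^\vee$ has values in~$Z^\vee$. Among them, the elements of~$B_{i-1}$ are those with $\res\beta=0$.

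\subsubsection{}
We first dispose of the classes which do not extend to~$\Pi$.

\begin{lem}\label{obstructed}
If $\xi\in B_i$ is not in the image of~$\jmath$, then $I(\psi,\xi)=0$ for every lift $\psi:\Gamma\to G/N_i$ of~$\overline\psi$.
\end{lem}

\begin{proof}
We may take $\psi_0=\psi$, and suppose that~$\Phi$ does not vanish on~$\mathcal A(\psi)$. Let $\alpha\neq0$ be the image of~$\xi$ in $H^3(Z\times\Gamma)$. We will find a place~$v$ and a permutation of the local lifts of~$\psi$ at~$v$ which preserves~$\Phi$, and which on each of its orbits shifts the local invariant by a non-zero constant. The sum over~$\varphi_v$ then vanishes, whatever the other components are.

Suppose first that $\alpha|_Z\neq0$. Since~$\Phi$ does not vanish, there is a place $v\notin S$ at which~$\psi$ maps~$\hmu$ onto~$Z$. Let~$\mathsf d$ be the automorphism of~$T_v$ given by $\iota\mapsto\iota$ and $\sigma\mapsto\iota^p\sigma$. The map $\varphi_v\mapsto\varphi_v\circ\mathsf d$ permutes the local lifts of~$\psi$ and preserves their types. Put $\overline T=T_v/\hmu^p$, and identify~$\hmu^p$ with~$\hmu$ by $\iota^p\mapsto\iota$. A local lift $\varphi_v:T_v\to E$ lies over $\overline T\to E_i$. So it pulls~$\xi$ back to a class
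$$\rho\in B(T_v/\overline T)=\Hom(\overline T,\hmu^\vee).$$
By Lemma~\ref{twolifts} and the second case of~\eqref{tame}, composition with~$\mathsf d$ shifts the invariant by~$\pm\rho(\iota)$. The restriction of~$\rho$ to $\hmu/\hmu^p\cong Z$ is the pullback of~$\xi$ to $B(\hmu/Z)$, and so it depends only on the type of~$\varphi_v$. It is non-zero, since its image in~$H^3(Z)$ under~\eqref{les} is~$\alpha|_Z$. Hence $\rho(\iota)\neq0$, as required.

Suppose now that $\alpha|_Z=0$. We have $H^2(Z)=0$ and $H^3(\Gamma)=0$. So the Hochschild--Serre spectral sequence of $Z\times\Gamma$ shows that $\alpha=\chi\cup u$, where $u\in Z^2(\Gamma,Z^\vee)$ has a non-zero class. We can represent~$\xi$ by a cochain~$\gamma$ on~$\Pi$ with $d\gamma=\chi\cup u$. Its restriction to $\Pi_\psi=\ker\chi$ is a cocycle. Choose $g\in N_{i-1}$ with $z=\chi(g)\neq0$, and write $s^g=g^{-1}sg$. By the standard homotopy between conjugation and the identity, $\gamma(s^g,t^g)-\gamma(s,t)$ differs by a coboundary from
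$$\pm\big(d\gamma(g,s^g,t^g)-d\gamma(s,g,t^g)+d\gamma(s,t,g)\big).$$
For $s,t\in\ker\chi$, this equals $\pm u(s,t)(z)$. Evaluation at~$z$ identifies~$Z^\vee$ with~$\mu_p$, so~$u(z)$ is a non-zero element of~$\Br(k)$. Choose~$v$ with $\inv_v(u(z))\neq0$. Conjugation by~$g$ permutes the local lifts of~$\psi$ at~$v$, because~$Z$ is central. It shifts the invariant by $\pm\inv_v(u(z))$.
\end{proof}

\subsubsection{}
We recall the Poisson formula (see \cite[Section 3]{FLN}, \cite[Section 2]{AO} or \cite[Section 3]{DY1}). Give each element of $\Hom(\Gamma_v,Z)$ the mass~$1/p$, and form the restricted product of these groups with respect to the unramified characters. For a locally constant function~$f$ with compact support on this product, one has
\begin{equation}\label{poisson}
\sum_{\eta\in\Hom(\Gamma,Z)}f(\eta)=\frac p{\#(Z^\vee)^\Gamma}\sum_{a\in H^1(\Gamma,Z^\vee)}\int f(\eta)\,e\Big(\sum_v\inv_v(\eta_v\cup a)\Big)d\eta.
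\end{equation}

\begin{lem}\label{identity}
One has
$$\sum_{\eta\in\Hom(\Gamma,Z)}\ \sum_{\xi\in B_i}I(\psi_0\eta,\xi)=\frac{ph_i}{h_{i-1}}\sum_{\beta\in\widetilde B(\overline\psi)}I(\overline\psi,\beta).$$
\end{lem}

\begin{proof}
By Lemma~\ref{obstructed}, only the classes $\xi=\jmath(\beta)$ contribute. Fix such a~$\beta$. For $\eta=(\eta_v)_v$ in the restricted product, let~$f(\eta)$ be the integral of $\Phi(\bphi)e(\langle\beta,\bphi\rangle)$ over the $\bphi\in\mathcal A(\overline\psi)$ with $\chi\circ\varphi_v=\eta_v$ for all~$v$, where each local lift has the mass $1/\#N_i$. Outside a finite set of places,~$\Phi$ forces~$\varphi_v$ to be unramified, and the local invariant is zero. So~$f$ is locally constant with compact support.

For global~$\eta$, we have $f(\eta)=I(\psi_0\eta,\xi)$. The integral on the right side of~\eqref{poisson} is $I(\overline\psi,\beta+\chi\cup a)$. By~\eqref{triple}, the class $\beta+\chi\cup a$ runs over $\jmath^{-1}(\xi)$, and takes each value $\#(Z^\vee)^\Gamma h_i/h_{i-1}$ times. It remains to sum over~$\xi$.
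\end{proof}

\subsection{Cancellation in the dual sum}
We sum Lemma~\ref{identity} over~$\overline\psi$. The classes $\beta\in B_{i-1}$ give the main term of Proposition~\ref{step}. We now show that the other classes are negligible.

\subsubsection{}
Let $\beta\in\widetilde B(\overline\psi)$. By Lemma~\ref{inflation}, it comes from the quotient $\Gamma/K_\beta$. We say that~$\beta$ is {\it ramified} at~$v$ if this quotient is.

\begin{lem}\label{ramified}
Let $v\notin S$ be a place at which~$\overline\psi$ is unramified and~$\beta$ is ramified. Let~$x$ be the trivial type or a type of level~$i$. Then the sum of $e(\inv_v(\varphi_v^*\widetilde\beta))$ over the local lifts of~$\overline\psi$ of type~$x$ is zero.
\end{lem}

\begin{proof}
We have $I_v\subset K$, and $\res\beta$ restricts to a non-zero homomorphism $I_v\to Z^\vee\cong\mu_p$. Every such homomorphism is the restriction of a Kummer class whose valuation at~$v$ is prime to~$p$. Moreover, $\res(\chi\cup a)=\pm a|_K$. So we can write $\beta=\beta'+\chi\cup a$, where~$\beta'$ is unramified at~$v$ and~$a$ is such a Kummer class.

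We permute the local lifts of type~$x$ by multiplying $\varphi_v(\sigma)$ on the left by an element $g\in N_{i-1}-N_i$. If $x=1$ we take any such~$g$, and otherwise we take $g=x(\iota)$. By Lemma~\ref{local}, this does not change the invariant of~$\beta'$. Indeed, in the second case both~$\sigma$ and~$\iota\sigma$ are Frobenius elements. On the other hand, it adds a fixed non-zero unramified character to $\chi\circ\varphi_v$. So it shifts the invariant of $\chi\cup a$ by a non-zero constant.
\end{proof}

\subsubsection{}
The next lemma completes the proof of Proposition~\ref{step}.

\begin{lem}
One has
$$\sum_{\overline\psi}\ \sum_{\beta\in\widetilde B(\overline\psi)-B_{i-1}}|I(\overline\psi,\beta)|\ll X\cL^{O(1)-A}.$$
\end{lem}

\begin{proof}
For $\bphi\in\mathcal A(\overline\psi)$, let~$\fn$ be the product of the large places whose type lies in~$\cC_i$. Let~$\fm$ be the product of the other ramified places outside~$S$. Then~$\overline\psi$ is unramified outside~$S$ and~$\fm$. We fix~$\fm$ and the components of~$\bphi$ at~$S$ and~$\fm$. Then either~$\Phi$ vanishes, or it is the indicator function of $1<\Nm\fn\leq Y$, for a number $Y\ll X/\Nm\fm$.

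We integrate over the other components. By Lemma~\ref{ramified}, the result is zero unless~$\beta$ is unramified outside~$S$ and~$\fm$. In that case, Lemma~\ref{local} shows that its absolute value is
\begin{equation}\label{nsum}
\bigg|\sum_{1<\Nm\fn\leq Y}\ \prod_{v\mid\fn}t_{\beta,\cC_i}(\Frob_v)\bigg|,
\end{equation}
where~$\fn$ runs over the squarefree products of large places not dividing~$\fm$.

Since $\beta\notin B_{i-1}$, the homomorphism $\res\beta:K\to Z^\vee$ is non-zero. Every $x\in\cC_i$ maps onto~$Z$, so $\partial_x\beta\neq0$ by~\eqref{resK}. By Lemma~\ref{character}, the function $t_{\beta,\cC_i}$ is a character of mean zero. It belongs to an extension of degree at most~$D$ which is unramified outside~$S$ and~$\fm$.

Suppose that~$\fm$ is good. Order the places by their norms, breaking ties in a fixed way. As $\fn\neq1$, we can write $\fn=\fn'v$, where~$v$ is the last place of~$\fn$. For fixed~$\fn'$, the sum over~$v$ is empty unless $Y/\Nm\fn'>y$. In that case it is $\ll\cL^{-A}Y/\Nm\fn'$ by~\eqref{cheb}, since the ties and the divisors of~$\fm$ account for only~$O(\cL)$ terms. Hence~\eqref{nsum} is $\ll Y\cL^{O(1)-A}$. If~$\fm$ is bad, we use the trivial bound $Y\cL^{O(1)}$.

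For a given~$\fm$, there are $\ll O(1)^{\omega(\fm)}$ choices for~$\overline\psi$, by Lemma~\ref{presentation}, and for the components at~$S$ and~$\fm$. The same is true for~$\beta$. Indeed, $\jmath(\beta)$ lies in the finite group~$B_i$, and two choices with the same image differ by $\chi\cup a$, where $a\in k^\times/k^{\times p}$ has valuations divisible by~$p$ outside~$S$ and~$\fm$. We conclude by summing over~$\fm$, using the trivial bound for the good ideals and Lemma~\ref{bad} for the bad ones.
\end{proof}

\subsection{Final calculations}
\subsubsection{}
We evaluate the sum~$\mathcal S_0$.

\begin{prop}\label{S0}
One has $\mathcal S_0=(h_0\,c(H,W)+o(1))X\cL^{b-1}$, provided that~$\varepsilon$ is small enough.
\end{prop}

\begin{proof}
We first remove the second condition in the definition of~$\Phi$. Fix~$i$. The local lifts at $v\notin S$ with type in $\cC-\cC_i$ have the total mass $t_{0,\cC-\cC_i}(\Frob_v)$, and by Lemma~\ref{character} this fixed character has mean at most $b-1$. The local lifts of any one type have total mass at most~$1$. By Lemma~\ref{mean}, the adelic lifts of height at most~$X$ with no large place of type in~$\cC_i$ have measure $\ll X\cL^{b-2+O(\varepsilon)}$. This is negligible.

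For $\beta\in B_0$ and $\Re(s)>1$, let~$\mathcal Z_\beta(s)$ be the integral of $e(\langle\beta,\bphi\rangle)H(\bphi)^{-s}$ over the adelic lifts of~$\pi$ which satisfy~$W$. It is the product of an entire factor at~$S$ and of an Euler product. By Lemma~\ref{local}, the factor at $v\notin S$ is
$$e(c_v)\big(1+t_{\beta,\cC}(\Frob_v)q_v^{-s}+O(q_v^{-w'\Re(s)})\big),$$
where $w'>1$ is fixed and $c_v=0$ for almost all~$v$. So~$\mathcal Z_\beta$ is the product of the Artin $L$-function of~$t_{\beta,\cC}$ and of a function which is holomorphic for $\Re(s)\geq1$. Its only possible pole in this half-plane is at $s=1$. By Lemmas~\ref{character} and~\ref{BrC}, the order of the pole is at most~$b$, and is less than~$b$ unless $\beta\in\Br_\cC$.

If $\beta\in\Br_\cC$, then $t_{\beta,\cC}=t_{0,\cC}$. The product of the ratios of the Euler factors of~$\mathcal Z_\beta$ and~$\mathcal Z_0$ then converges uniformly for real $s\geq1$, and we get
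$$\lim_{s\to1^+}(s-1)^b\mathcal Z_\beta(s)=\int_{W\times\prod_{v\notin S}\Lambda_v}e\Big(\sum_v\inv_v(\varphi_v^*\widetilde\beta)\Big)d\tau_H.$$
By the orthogonality of characters,
$$\lim_{s\to1^+}(s-1)^b\sum_{\beta\in B_0}\mathcal Z_\beta(s)=\#\Br_\cC\cdot\,\tau_H(W^{\Br}).$$
Orthogonality also shows that $\sum_{\beta\in B_0}\mathcal Z_\beta$ is a general Dirichlet series with non-negative coefficients. The claim follows from Delange's Tauberian theorem~\cite{Delange}. (If the limit is zero, we apply the theorem after adding~$\zeta(s)^b$.)
\end{proof}

\subsubsection{}
We can now prove the statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{main}]
Propositions~\ref{step} and~\ref{S0} give
$$\mathcal S_m=\frac{\#N}{h_0}\,\mathcal S_0+O(X/\cL)=\#N\cdot(c(H,W)+o(1))X\cL^{b-1}.$$
The lifts counted by~$\mathcal S_m$ are generic. Conversely, a generic lift of height at most~$X$ which satisfies~$W$ is counted, unless for some~$i$ no large place has its type in~$\cC_i$. By Proposition~\ref{missing} with $\cC'=\cC-\cC_i$, there are $\ll X\cL^{b-2+O(\varepsilon)}$ such lifts. This proves~\eqref{formula} for generic lifts.

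Let~$\varphi$ be a lift which surjects onto~$G$. The group $N'=\varphi(\ker(\Gamma\to E_0))$ is normal in~$G$, and the reduction~$\pi'$ of~$\varphi$ modulo~$N'$ factors through~$E_0$. As~$E_0$ is topologically finitely generated, there are finitely many possible pairs $(N',\pi')$. In particular, only finitely many~$\varphi$ have $N'=1$. Otherwise,~$\varphi$ is a generic lift for the pair $(N',\pi')$, and the group~$E'$ attached to this pair is the image of~$\varphi$ in~$E$.

Suppose that~$\varphi$ is regular but not generic. Then $N'\neq N$, and~$E'$ has the same orbits on~$\cC$ as~$E$. Since~$\cC$ generates~$N$, at most $b-1$ of them lie in~$N'(-1)$. By Theorem~\ref{upper} for $(N',\pi')$, there are $o(X\cL^{b-1})$ such lifts of height at most~$X$. This proves~\eqref{formula} for regular lifts.

Finally, suppose that a lift~$\varphi$ satisfies~$W$. Consider the families which agree with~$\varphi$ on a sufficiently large finite set of places, and have types in $\cC\cup\{1\}$ elsewhere. They lie in~$W^{\Br}$ by the reciprocity law, and they form a set of positive measure. Hence $c(H,W)>0$.
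\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
(1) As in the preceding proof, every surjection $\varphi:\Gamma\to G$ is a generic lift for exactly one pair $(N,\pi)$ with~$\pi$ factoring through $\Gal(k(\mu)/k)$, apart from finitely many~$\varphi$ which themselves factor through this group. There are finitely many such pairs. For each pair which has a lift, Theorem~\ref{main} gives an asymptotic formula with a positive constant. The pair with $N=G$ has the trivial lift. We add these formulas and divide by $\#\Aut(G)$.

(2) Let~$p$ be the characteristic of the finite field, and take $N=G$. The norm of the discriminant is~$H^a$, where $a=\#G\cdot(1-1/p)$ and~$H$ is a height whose minimal types are those with an image of order~$p$. Each quotient of the lower central series of~$G$ has an $\FF_p$-basis consisting of elementary matrices, and these have order~$p$. Refining the series along these bases shows that~$H$ is centrally balanced.

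Every surjection $\Gamma\to G$ maps onto $G\times\Gal(k(\mu_p)/k)$, because the two factors have coprime orders. The action of~$E$ on~$\cC$ factors through this product. So~$E'$ and~$E$ have the same orbits on~$\cC$, and the argument given for regular lifts shows that the non-generic surjections are negligible. Hence~\eqref{formula} holds with~$\varphi$ running over all surjections.
\end{proof}

\begin{thebibliography}{ALOWW25}

\bibitem[AB26]{AB} B.~Alberts and A.~Bucur, \emph{Counting number fields using multiple Dirichlet series}, arXiv:2602.23619.

\bibitem[ALOWW25]{ALOWW} B.~Alberts, R.~J.~Lemke Oliver, J.~Wang and M.~M.~Wood, \emph{Inductive methods for counting number fields}, preprint, 2025.

\bibitem[AO21]{AO} B.~Alberts and E.~O'Dorney, \emph{Harmonic analysis and statistics of the first Galois cohomology group}, arXiv:2102.11223.

\bibitem[DY22a]{DY1} R.~Darda and T.~Yasuda, \emph{Torsors for finite group schemes of bounded height}, arXiv:2207.03642.

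\bibitem[DY22b]{DY2} R.~Darda and T.~Yasuda, \emph{The Batyrev--Manin conjecture for DM stacks}, preprint, 2022.

\bibitem[Del54]{Delange} H.~Delange, \emph{G\'en\'eralisation du th\'eor\`eme de Ikehara}, Ann. Sci. \'Ecole Norm. Sup. 71 (1954), 213--242.

\bibitem[ESZB23]{ESZB} J.~S.~Ellenberg, M.~Satriano and D.~Zureick-Brown, \emph{Heights on stacks and a generalized Batyrev--Manin--Malle conjecture}, Forum Math. Sigma 11 (2023), e14.

\bibitem[FLN18]{FLN} C.~Frei, D.~Loughran and R.~Newton, \emph{The Hasse norm principle for abelian extensions}, Amer. J. Math. 140 (2018), 1639--1685.

\bibitem[HZ25]{HZ} W.~Hansen and A.~Zanoli, \emph{Counting $D_4$-field extensions by multi-invariants}, arXiv:2507.12342.

\bibitem[HW20]{HW} Y.~Harpaz and O.~Wittenberg, \emph{Z\'ero-cycles sur les espaces homog\`enes et probl\`eme de Galois inverse}, J. Amer. Math. Soc. 33 (2020), 775--805.

\bibitem[Kim15]{Kim} M.~Kim, \emph{Arithmetic Chern--Simons theory I}, arXiv:1510.05818.

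\bibitem[Kl\"u20]{Kluners} J.~Kl\"uners, \emph{The asymptotics of nilpotent Galois groups}, arXiv:2011.04325.

\bibitem[KM04]{KM} J.~Kl\"uners and G.~Malle, \emph{Counting nilpotent Galois extensions}, J. Reine Angew. Math. 572 (2004), 1--26.

\bibitem[Koc02]{Koch} H.~Koch, \emph{Galois theory of $p$-extensions}, Springer, 2002.

\bibitem[KP21]{KP1} P.~Koymans and C.~Pagano, \emph{On Malle's conjecture for nilpotent groups, I}, arXiv:2103.17223.

\bibitem[KP23]{KP2} P.~Koymans and C.~Pagano, \emph{Malle's conjecture for fair counting functions}, arXiv:2309.04838.

\bibitem[LO77]{LO} J.~C.~Lagarias and A.~M.~Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in: Algebraic number fields, Academic Press, 1977, 409--464.

\bibitem[LOS24]{LOS} R.~J.~Lemke Oliver and A.~Smith, \emph{Faithful Artin induction and the Chebotarev density theorem}, arXiv:2405.08383.

\bibitem[LS24]{LS} D.~Loughran and T.~Santens, \emph{Malle's conjecture and Brauer groups of stacks}, arXiv:2412.04196.

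\bibitem[LS26]{LS2} D.~Loughran and T.~Santens, \emph{The leading constant in Malle's conjecture}, arXiv:2606.04983.

\bibitem[Mal04]{Malle} G.~Malle, \emph{On the distribution of Galois groups, II}, Experiment. Math. 13 (2004), 129--135.

\bibitem[MS26]{MS} J.~B.~Miller and T.~Santens, \emph{A refined Malle conjecture for Heisenberg groups}, arXiv:2607.06476.

\bibitem[NSW08]{NSW} J.~Neukirch, A.~Schmidt and K.~Wingberg, \emph{Cohomology of number fields}, second edition, Springer, 2008.

\bibitem[San25]{Santens} T.~Santens, \emph{The leading constant in Malle's conjecture over function fields}, arXiv:2512.12838.

\bibitem[ST22]{ST} A.~Shankar and F.~Thorne, \emph{On the asymptotics of cubic fields ordered by general invariants}, preprint, 2022.

\bibitem[SV25]{SV} A.~Shankar and I.~Varma, \emph{Malle's conjecture for Galois octic fields over~$\QQ$}, preprint, 2025.

\bibitem[Smi17]{Smith} A.~Smith, \emph{$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture}, arXiv:1702.02325.

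\bibitem[Sta74]{Stark} H.~M.~Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. 23 (1974), 135--152.

\bibitem[Tao12]{Tao} T.~Tao, \emph{Higher order Fourier analysis}, Amer. Math. Soc., 2012.

\bibitem[Tav25]{Tavernier} J.~Tavernier, \emph{Counting abelian number fields with restricted ramification type}, preprint, 2025.

\bibitem[Ten15]{Tenenbaum} G.~Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}, third edition, Amer. Math. Soc., 2015.

\bibitem[Wan25]{Wang} J.~Wang, \emph{Counterexamples for T\"urkelli's modification on Malle's conjecture}, arXiv:2502.04261.

\bibitem[Woo10]{Wood} M.~M.~Wood, \emph{On the probabilities of local behaviors in abelian field extensions}, Compos. Math. 146 (2010), 102--128.

\bibitem[Wri89]{Wright} D.~J.~Wright, \emph{Distribution of discriminants of abelian extensions}, Proc. London Math. Soc. 58 (1989), 17--50.

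\end{thebibliography}

\end{document}
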